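\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=\textnormal{(\roman*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\FQ}{F_{\mathbb Q}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\hgt}{ht}

\title{Hall's theorem for rational numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every rational number is a sum of two rational numbers whose partial quotients are at most~$7$. This answers a question of Bourgain, prompted by a problem of Kenyon. With a larger bound on the partial quotients, every fraction $b/q$ is a sum of two such numbers with denominator $O(q^{2+\ep})$, and of three with denominator $O(q^{1+\ep})$. We also pass from real to rational solutions for any finite system of M\"obius maps. As an application, we prove a conjecture of Chan and Pak on the relative number of linear extensions, the poset counterpart of the inverse problem for effective resistance.
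\end{abstract}

\maketitle

\section{Introduction}

\subsection{Sums of continued fractions}
Write $[a_0;a_1,a_2,\ldots]$ for a finite or infinite continued fraction with $a_0\in\Z$. We call the positive integers $a_1,a_2,\ldots$ its \emph{partial quotients}, and never restrict~$a_0$. Let $F(m)$ be the set of irrational numbers with all partial quotients at most~$m$. Let $\FQ(m)$ be the set of rational numbers for which one of the two expansions has this property.

In 1947, Hall \cite{Hall} proved that every number in the interval $(\sqrt2-1,\,4\sqrt2-4)$ is a sum of two elements of $F(4)\cap(0,1)$. In particular, $F(4)+F(4)=\R$. Later work showed that
\begin{equation}\label{eq:real}
F(3)+F(3)\neq\R \qquad\text{and}\qquad F(3)-F(3)=\R,
\end{equation}
see \cite{Cus,Div} for the first statement and \cite{Ast1,Ast2} for the second. The proofs produce the summands as limits of nested intervals, so the summands are irrational even when their sum is rational. We show that both expansions can be made to terminate.

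\begin{thm}[Main theorem]\label{t:main}
We have
\[
\FQ(7)+\FQ(7)\,=\,\Q.
\]
Moreover, every rational number in $(\sqrt2-1,\,4\sqrt2-4)$ is a sum of two elements of $\FQ(9)\cap(0,1)$. In both statements, each summand can be taken to have at most one partial quotient greater than~$4$.
\end{thm}

The number of summands clearly cannot be reduced, and the constant is not far from optimal:

\begin{prop}\label{p:three}
We have $\FQ(3)+\FQ(3)\ne\Q$.
\end{prop}

\subsection{Kenyon's problem}\label{ss:Kenyon}
The problem of finding a rational version of Hall's theorem is due to Kenyon. Bourgain \cite[\S1]{Bou} turned it into two questions about the fractions $b/q$ in a suitable interval. The first asks whether $b/q$ is a sum of boundedly many positive fractions $b_i/q$ with bounded partial quotients. The second asks whether $b/q$ is a sum of two, or at least of boundedly many, rationals with bounded partial quotients and arbitrary denominators. Theorem~\ref{t:main} answers the second question in its stronger form.

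Bourgain proved a substitute, using the circle method of \cite{BK}. He wrote $b/q\in(0,1)$ as a signed sum of fractions whose partial quotients add up to $O(\log q)$. His statement puts no absolute bound on the number of summands. Part~(i) of the next theorem gives the same estimate with two summands, and part~(iii) comes within a factor $O(q^\ep)$ of the denominator in the first question.

\begin{thm}\label{t:denom}
For every $0<\ep\le1$ there are $M,C>0$ such that the following hold for all integers $q\ge1$.
\begin{enumerate}
\item Every fraction $b/q$ is a sum of two elements of $\FQ(M)$ with a common denominator at most $Cq^{2+\ep}$.
\item For all but at most $Cq^{1-\ep/2}$ residues $b$ modulo~$q$, this denominator can be taken to be at most $q^{1+\ep}$.
\item Every fraction $b/q$ is a sum of three elements of $\FQ(M)$ with a common denominator at most $Cq^{1+\ep}$.
\end{enumerate}
\end{thm}

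For a reduced fraction $b/q$ the common denominator must be a multiple of~$q$, so the exponents in (ii) and (iii) are optimal up to~$\ep$.

The proofs of Theorems~\ref{t:main} and~\ref{t:denom} are elementary. We expand both terms of a real solution of $\alpha+\beta=b/q$ at the same time. The two tails are related by a matrix that takes only finitely many values. When a value occurs twice, we follow the expansions forward to one occurrence and then backward from the other. This gives a rational solution, and only the partial quotient at the turning point can grow.

This argument uses the fact that the map $z\mapsto b/q-z$ fixes~$\infty$. For general M\"obius maps we use Selberg's eigenvalue bound in place of the pigeonhole principle.

\begin{thm}\label{t:mobius}
For all $k,m\ge1$ there are $M,C>0$ with the following property. Let $H\ge2$, and let $g_1,\ldots,g_k$ be M\"obius maps given by nonsingular integer matrices with entries in $[-H,H]$. Suppose that $\alpha\in\R$ satisfies
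\[
g_i(\alpha)\in F(m)\cap(0,1)\quad\text{for all }\ 1\le i\le k.
\]
Then for every $0<\ep\le1$ there is $x\in\Q$ such that, for all~$i$,
\[
g_i(x)\in\FQ(M),\qquad |g_i(x)-g_i(\alpha)|<\ep,
\]
and the denominator of $g_i(x)$ is at most $(H/\ep)^C$.
\end{thm}

Note that $M$ does not depend on the maps. For example, Hall \cite{Hall} also showed that every real $r>1$ is a product of two elements of $F(4)$. Applying the theorem to integer translates of $z$ and $r/z$, we see that every rational $r>1$ is a product of two elements of $\FQ(M)$, for an absolute constant~$M$. Similarly, by Lemma~\ref{l:cantor} below, every set of $k$ rationals has a translate inside $\FQ(M)$, where $M$ depends only on~$k$.

\subsection{Connections to inverse problems}
For a rational $x=[a_0;a_1,\ldots,a_\ell]\ge0$, put $\rS(x):=a_0+\ldots+a_\ell$. In combinatorial applications, $\rS(x)$ is the size of an object that encodes~$x$, and the summands have to be nonnegative.

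\begin{cor}\label{c:pos}
Every fraction $w=b/q>0$ is a sum of two rationals $x,y\ge0$ with
\[
\rS(x)+\rS(y)\,\le\, w+C\Big(\frac1w+\log 2q\Big),
\]
where $C$ is an absolute constant.
\end{cor}

Our starting point is the paper of Chan, Kontorovich and Pak \cite{CKP}. Using Bourgain's result, they realize every $c/t\in(0,1)$ as the effective resistance of an edge in a simple planar graph of size $O(\max\{t/c,\,t/(t-c),\,\log t\})$. See also Kenyon's related theorem on squared rectangles \cite{Ken}. Corollary~\ref{c:pos} with $w=(t-c)/c$ shows that two continued fractions suffice in their construction \cite[Thm~1.5]{CKP}.

The number of summands matters for the corresponding problem on posets, which is left open in \cite[\S4.2]{CKP} because the known way of adding two ratios cannot be iterated. Let $e(P)$ be the number of linear extensions of a finite poset~$P$. For $z\in P$, the \emph{relative number of linear extensions} is
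\[
\rho(P,z)\,:=\,\frac{e(P)}{e(P-z)}\,.
\]
Chan and Pak \cite{CP} realized every ratio $d/c\ge3$ with $d/c+O(\log d\,\log\log d)$ elements. They conjectured that $d/c+O(\log d)$ elements suffice, and asked whether the condition $d/c\ge3$ can be weakened or dropped. Ghodsi \cite{Gho} recently extended their bound to $d/c\ge1+\ep$. We prove the conjecture and treat all ratios.

\begin{thm}\label{t:poset}
For all integers $d>c\ge1$ there is a poset $P$ of width at most two and an element $z\in P$, such that $\rho(P,z)=d/c$ and
\[
|P|\,\le\,\frac dc+C\Big(\frac d{d-c}+\log d\Big),
\]
where $C$ is an absolute constant.
\end{thm}

For posets of width two, this is optimal up to a constant factor for every reduced fraction:

\begin{prop}\label{p:poset}
Let $\rho(P,z)=d/c>1$ be a reduced fraction. Then $|P|\ge d/c$ and $|P|\ge d/(d-c)$. If $P$ has width two, then also $|P|\ge\log_2d$.
\end{prop}

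\section{Preliminaries}

The gluing of two expansions in \S\ref{ss:glue} and \S\ref{ss:states} is our main tool. The rest of this section is standard material, stated in the form that we need.

\subsection{Basic definitions}
Matrices act on $\R\cup\{\infty\}$ by M\"obius maps, and $\|\cdot\|$ denotes the distance to the nearest integer. We write $X\ll Y$ for $X=O(Y)$. The convergents $u_n/v_n=[a_0;a_1,\ldots,a_n]$ of a number $x$ satisfy $v_n\ge2^{(n-1)/2}$. Whenever $a_{n+1}$ exists, we also have $v_{n+1}\le(a_{n+1}+1)v_n$ and
\begin{equation}\label{eq:conv}
\frac1{(a_{n+1}+2)\,v_n^2}\,\le\,\Big|x-\frac{u_n}{v_n}\Big|\,\le\,\frac1{v_nv_{n+1}}\,\le\,\frac1{a_{n+1}v_n^2}\,,
\end{equation}
see \cite[Ch.~X]{HW}. By the growth of $v_n$, if $x\in\FQ(M)$ is nonnegative and has denominator~$D$, then
\begin{equation}\label{eq:S}
\rS(x)\,\le\, x+M(2\log_2D+1).
\end{equation}

A real number $x$ is \emph{$M$-badly approximable} if $|x-u/v|\ge1/(Mv^2)$ for all fractions $u/v\ne x$. We allow $x$ to be rational. By \eqref{eq:conv}, the partial quotients of such an $x$ are at most~$M$. Conversely, every element of $F(m)$ is $(m+2)$-badly approximable, by \eqref{eq:conv} and Legendre's theorem.

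We will use the identity
\begin{equation}\label{eq:neg}
p-[0;c_1,c_2,\ldots]\,=\,[p-1;\,1,\,c_1-1,\,c_2,\ldots].
\end{equation}
Zero entries are removed by the rules
\begin{equation}\label{eq:zero}
[\ldots,p,0,p',\ldots]=[\ldots,p+p',\ldots]\qquad\text{and}\qquad[\ldots,p,p',0]=[\ldots,p].
\end{equation}
In particular, $-F(m)\subseteq F(m+1)$ and $-\FQ(m)\subseteq\FQ(m+1)$.

\subsection{Gluing}\label{ss:glue}
Fix $m\ge1$ and put $L:=(m+1)^3$. Let $\alpha=[a_0;a_1,\ldots]\in F(m)$ and $T>1$. Let $n$ be the least odd index with $v_{n-1}\ge T$, and define
\[
\gamma(\alpha,T):=\begin{pmatrix}u_n&u_{n-1}\\ v_n&v_{n-1}\end{pmatrix}=W_{a_0}W_{a_1}\cdots W_{a_n},
\quad\text{where}\quad W_a:=\begin{pmatrix}a&1\\1&0\end{pmatrix}.
\]
Since $n$ is odd, $\gamma(\alpha,T)\in\SL_2(\Z)$. Since $n\ge3$ and $v_{n-3}<T$, both columns $(u,v)$ of this matrix satisfy
\begin{equation}\label{eq:frame}
T\le v\le LT\qquad\text{and}\qquad|u-\alpha v|\le1/T.
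\end{equation}

\begin{lemma}\label{l:glue}
Let $\alpha,\alpha'\in F(m)$ and $T,T'>1$. Put $\gamma:=\gamma(\alpha,T)$ and $\gamma':=\gamma(\alpha',T')$, and let $(U,D)$ be the first column of $\gamma\gamma'^{-1}$.
\begin{enumerate}
\item We have $|D|\le L^2TT'$ and $|U-\alpha D|\le2LT'/T$.
\item If $D=0$, then $\gamma$ and $\gamma'$ have the same bottom row, $\gamma\gamma'^{-1}$ is a translation by an integer, and $\|\alpha-\alpha'\|\le T^{-2}+T'^{-2}$.
\item If $D\ne0$, then $U/D$ has an expansion in which all partial quotients are at most $2m+1$, and at most one of them exceeds~$m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Primed letters refer to $\alpha'$. We have
\[
U=u_nv'_{n'-1}-u_{n-1}v'_{n'}\qquad\text{and}\qquad D=v_nv'_{n'-1}-v_{n-1}v'_{n'},
\]
so (i) follows from \eqref{eq:frame}. The two bottom rows are primitive vectors with positive entries, so they coincide when $D=0$. In that case $\gamma\gamma'^{-1}$ has bottom row $(0,1)$, and is thus an integer translation. It takes $u'_{n'}/v'_{n'}$ to $u_n/v_n$, and (ii) follows from \eqref{eq:frame}.

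For (iii), put $x:=U/D=\gamma\gamma'^{-1}(\infty)$. While $n,n'\ge1$ and $a_n=a'_{n'}$, cancel the last factors of $\gamma$ and~$\gamma'$. This does not change~$x$. Keeping the notation, we may assume that $n=0$, or $n'=0$, or $a_n\neq a'_{n'}$.

We have $W_a(z)=a+1/z$ and $W_a^{-1}(z)=1/(z-a)$. If $n'=0$, then $\gamma'^{-1}(\infty)=0$ and $x=[a_0;a_1,\ldots,a_{n-1}]$, so we are done. Otherwise $\gamma'^{-1}(\infty)=-[0;a'_{n'},\ldots,a'_1]$, and therefore
\[
x=\big[a_0;\,\ldots,\,a_{n-1},\ (a_n-a'_{n'})-[0;a'_{n'-1},\ldots,a'_1]\,\big].
\]
If $n\ge1$ and $a_n<a'_{n'}$, rewrite this as
\[
x=\big[a_0;\,\ldots,\,a_{n-2},\ a_{n-1}-[0;\,a'_{n'}-a_n,\,a'_{n'-1},\ldots,a'_1]\,\big].
\]
In all cases, we obtain
\[
x=\big[p_0;\ldots,p_{i-1},\,p_i-[0;c_1,\ldots,c_j]\big]
\]
with $i,j\ge0$, where $p_0\in\Z$ and $p_1,\ldots,p_i,c_1,\ldots,c_j\in\{1,\ldots,m\}$. If $j=0$, we are done. If $j\ge1$, then \eqref{eq:neg} gives
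\[
x=[p_0;\ldots,p_{i-1},\,p_i-1,\,\mathbf 1,\,c_1-1,\,c_2,\ldots,c_j].
\]
Apart from the integer part, only the two neighbors of the bold entry can vanish. Remove the zeros by \eqref{eq:zero}. A final zero only shortens the expansion, which cannot become empty since $x\neq\infty$. An interior zero merges the bold entry with $p_{i-1}$ or with~$c_2$. The merged entry is either the integer part or at most $m+1+m$.
\end{proof}

\subsection{States}\label{ss:states}
Fix a sign $\sigma=\pm1$. Let $\alpha,\beta\in F(m)$ satisfy $\alpha+\sigma\beta=r\in\Q$. The \emph{state} of this solution at level $T>1$ is the matrix
\[
\Phi(\alpha,\beta,T):=\gamma(\beta,T)^{-1}\,J_r\,\gamma(\alpha,T),
\quad\text{where}\quad J_r:=\begin{pmatrix}-\sigma&\sigma r\\0&1\end{pmatrix}.
\]
Note that $J_r(\alpha)=\beta$ and $J_r(\infty)=\infty$.

\begin{lemma}\label{l:count}
Let $q\ge1$ and $\eta>0$. The solutions with $r\in\frac1q\Z$, taken at all levels $T>1$, have $O_{m,\eta}(q^{2+\eta})$ distinct states in total.
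\end{lemma}

\begin{proof}
Put
\[
N_\alpha:=\begin{pmatrix}T&-T\alpha\\0&1/T\end{pmatrix},\qquad A:=N_\alpha\,\gamma(\alpha,T),\qquad B:=N_\beta\,\gamma(\beta,T).
\]
The matrices $A$ and $B$ have determinant~$1$. By \eqref{eq:frame}, their top rows are bounded by~$1$ and their bottom rows by~$L$. Direct multiplication gives $N_\beta J_r=\mathrm{diag}(-\sigma,1)N_\alpha$. Hence $\Phi=B^{-1}\mathrm{diag}(-\sigma,1)A$ has entries bounded by $2L$.

Thus $q\Phi$ is an integer matrix with determinant $-\sigma q^2$ and entries bounded by $2Lq$. There are $O(q^2)$ choices for its diagonal, and each determines the product of the other two entries. If this product is nonzero, the divisor bound leaves $O(q^\eta)$ choices for them. If it is zero, there are $O(q^\eta)$ choices for the diagonal and $O(q)$ for the rest.
\end{proof}

\begin{lemma}\label{l:collide}
Let $\alpha+\sigma\beta=r$ and $\alpha'+\sigma\beta'=r'$ be two solutions as above, and suppose that $\Phi(\alpha,\beta,T)=\Phi(\alpha',\beta',T')$. Let $(U,D)$ and $(\widetilde U,\widetilde D)$ be the first columns of
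\[
G:=\gamma(\alpha,T)\,\gamma(\alpha',T')^{-1}\qquad\text{and}\qquad\widetilde G:=\gamma(\beta,T)\,\gamma(\beta',T')^{-1}.
\]
Then $|\widetilde D|=|D|$. If $D\ne0$, then $U/D+\sigma\,\widetilde U/\widetilde D=r$. If $D=0$, then $r-r'\in\Z$.
\end{lemma}

\begin{proof}
The hypothesis says that $J_rG=\widetilde GJ_{r'}$. Comparing the first columns gives $\widetilde D=-\sigma D$ and $\widetilde U=U-rD$, which proves the first two claims. If $D=0$, then $G$ and $\widetilde G$ are integer translations by Lemma~\ref{l:glue}(ii). Comparing the upper right entries gives $r-r'\in\Z$.
\end{proof}

\subsection{Real solutions}
We use the usual Cantor set construction of badly approximable numbers, cf.~\cite{Sch}. Fix integers $k\ge1$ and $R>2k$. For $j\in\Z$, an \emph{interval of level $j$} is an interval $[sR^{-j},(s+1)R^{-j}]$ with $s\in\Z$.

\begin{lemma}\label{l:cantor}
Let $f_i(z)=\lambda_iz+\mu_i$, for $1\le i\le k$, be real affine maps with $\lambda_i\ne0$. Let $I$ be an interval of level~$j_0$. Call $\xi\in I$ \emph{safe} if
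\[
\Big|f_i(\xi)-\frac uv\Big|\ge\frac1{8R^2v^2}
\]
for all $i$ and all integers $u$ and $v\ge1$ with $4|\lambda_i|v^2>R^{j_0-1}$. Then for every $j\ge j_0$, at least $(R-2k)^{j-j_0}$ subintervals of $I$ of level $j$ contain a safe point.
\end{lemma}

\begin{proof}
Each triple $(i,u,v)$ forbids an open interval centered at $f_i^{-1}(u/v)$. Give this interval rank $j$ if $R^{j-1}<4|\lambda_i|v^2\le R^j$. Its length is then less than $R^{-j-1}$. For fixed $i$ and~$j$, distinct centers are at least $4R^{-j}$ apart. So the forbidden intervals with these $i$ and $j$ which meet a given interval of level $j$ are concentric. Together they meet at most two of its $R$ subintervals of level $j+1$.

Start with $I$, and discard these subintervals successively for $j=j_0,j_0+1,\ldots$ Every surviving interval keeps at least $R-2k$ subintervals. Every nested sequence of surviving intervals shrinks to a safe point.
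\end{proof}

If $R^{j_0-1}<4|\lambda_i|$ for all~$i$, then no fraction is exempt, and every safe point satisfies $f_i(\xi)\in F(8R^2)$.

\subsection{The hyperbolic plane}\label{ss:hyp}
This subsection is used only for Theorem~\ref{t:mobius}. Let $\HH$ be the upper half-plane with the hyperbolic metric, and write $\ii=\sqrt{-1}$. For a reduced fraction $p=u/v\in\Q\cup\{\infty\}$, define
\[
\hgt_p(z):=\frac{\operatorname{Im}z}{|vz-u|^2}\qquad\text{and}\qquad\hgt(z):=\max_p\,\hgt_p(z).
\]
We have $\hgt_{\gamma p}(\gamma z)=\hgt_p(z)$ for $\gamma\in\SL_2(\Z)$. Moving $p$ to $\infty$, we see that $\log\hgt_p$ is $1$-Lipschitz, and that $\hgt_p\cdot\hgt_{p'}\le1$ for $p\ne p'$.

For $\xi\in\R$, let $\ell_\xi$ be the vertical geodesic over~$\xi$. If $p\notin\{\xi,\infty\}$, the maximum of $\hgt_p$ on $\ell_\xi$ is $1/(2v^2|\xi-p|)$. Therefore,
\begin{equation}\label{eq:dict}
\xi\text{ is $M$-badly approximable}\iff\hgt_p\le M/2\text{ on }\ell_\xi\text{ for all }p\notin\{\xi,\infty\}.
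\end{equation}

We need two known results. The first is a special case of the stability of local quasi-geodesics. Angles are interior angles, so $\pi$ means going straight.

\begin{lemma}[see {\cite[Ch.~3]{CDP}}]\label{l:broken}
For every $\theta>0$ there are $t_0,\Delta>0$ with the following property. Suppose a path in $\HH$ consists of finitely many geodesic pieces of length at least $t_0$, meeting at angles at least~$\theta$. The first and last pieces may be rays. Then the endpoints of the path are distinct, and the path is within Hausdorff distance $\Delta$ of the geodesic joining them.
\end{lemma}

For $N\ge3$, let $\Gamma(N)$ be the principal congruence subgroup, and give the surface $X_N:=\Gamma(N)\backslash\HH$ its normalized area measure~$\mu$. Let $\mathcal M_tf(z)$ be the average of $f$ over the endpoints of the geodesics of length $t$ issuing from~$z$.

\begin{lemma}[Selberg \cite{Sel}]\label{l:selberg}
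The norm of $\mathcal M_t$ on the functions of mean zero in $L^2(X_N)$ tends to $0$ as $t\to\infty$, uniformly in~$N$.
\end{lemma}

Indeed, by Selberg's theorem the spectrum of the Laplacian on this space lies in $[3/16,\infty)$. The operator $\mathcal M_t$ acts through the spherical function. On this range, its modulus is at most the spherical function of eigenvalue $3/16$, which tends to~$0$.

\section{Proofs of results}

\subsection{Proof of Theorem~\ref{t:main}}
Let $r\in\Q$, and suppose that $r=\alpha+\sigma\beta$ with $\alpha,\beta\in F(m)$. By Lemma~\ref{l:count}, the state $\Phi(\alpha,\beta,T)$ takes the same value for infinitely many integers $T\ge2$. Fix one of them, $T'$, and let $T\to\infty$ through the others.

Apply Lemma~\ref{l:collide} with $\alpha'=\alpha$ and $\beta'=\beta$. For $T>LT'$, the bottom rows of $\gamma(\alpha,T)$ and $\gamma(\alpha,T')$ differ, so $D\ne0$. We obtain rationals $x=U/D$ and $y=\widetilde U/\widetilde D$ with $x+\sigma y=r$. By Lemma~\ref{l:glue}(iii), both lie in $\FQ(2m+1)$ and have at most one partial quotient greater than~$m$. By Lemma~\ref{l:glue}(i), we have $x\to\alpha$ and $y\to\beta$.

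For the second statement of the theorem, take $\sigma=1$, $m=4$ and $\alpha,\beta\in(0,1)$ given by Hall's theorem. Then $x,y\in(0,1)$ for large~$T$.

For the first statement, take $\sigma=-1$ and $m=3$, as we may by \eqref{eq:real}. For large~$T$, the first three partial quotients of $y$ are those of~$\beta$. By \eqref{eq:neg} and \eqref{eq:zero}, passing from $y$ to $-y$ replaces the first two of them by partial quotients at most~$4$, and keeps all later ones. Thus $r=x+(-y)$ is the required sum.\qed

\subsection{Proof of Theorem~\ref{t:denom}}
Put $\eta:=\ep/100$, and fix an even integer $R$ with $R-4\ge R^{1-\eta}$. Let $m:=8R^2$, $M:=2m+1$ and $\sigma:=1$. All implied constants in this proof depend only on~$\ep$.

Let $r\in\R$ and $T^2\ge3R$, and let $j\ge1$ be maximal with $3R^j\le T^2$. Apply Lemma~\ref{l:cantor} to the maps $z$ and $r-z$ on $I=[0,1]$. Among the resulting intervals of level~$j$, keep those whose index $s$ has the more frequent parity, and pick one safe point in each. This gives a set $\cA(r,T)$ such that
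\begin{equation}\label{eq:A}
|\cA(r,T)|\gg T^{2(1-\eta)},\qquad\alpha,\ r-\alpha\in F(m),\qquad\|\alpha-\alpha'\|\ge3/T^2,
\end{equation}
for all $\alpha\in\cA(r,T)$ and all other $\alpha'\in\cA(r,T)$.

Let $E(q,H)$ be the set of $b\in\{0,\ldots,q-1\}$ such that $b/q$ is not a sum of two elements of $\FQ(M)$ with a common denominator at most~$H$. This property depends only on $b/q$ modulo~$1$.

\begin{lemma}\label{l:exc}
For all $q,H\ge1$, we have $|E(q,H)|\ll q^{2+\eta}H^{\eta-1}$.
\end{lemma}

\begin{proof}
Put $T:=\sqrt H/L$. If $T^2<3R$, then $H\ll1$ and the bound is trivial. Otherwise, consider all pairs $(b,\alpha)$ with $b\in E(q,H)$ and $\alpha\in\cA(b/q,T)$. We claim that their states $\Phi(\alpha,\,b/q-\alpha,\,T)$ are distinct.

Suppose that $(b,\alpha)$ and $(b',\alpha')$ have the same state, and apply Lemma~\ref{l:collide}. If $D\ne0$, then by Lemma~\ref{l:glue} the fraction $b/q$ is a sum of two elements of $\FQ(M)$ with denominator $|D|\le L^2T^2=H$. This contradicts the choice of~$b$. So $D=0$, and hence $b=b'$. Lemma~\ref{l:glue}(ii) now gives $\|\alpha-\alpha'\|\le2/T^2$, so $\alpha=\alpha'$ by \eqref{eq:A}. This proves the claim.

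By \eqref{eq:A} and Lemma~\ref{l:count}, we conclude that $|E(q,H)|\,H^{1-\eta}\ll q^{2+\eta}$.
\end{proof}

Since $(2+\ep)(1-\eta)\ge2+\eta$, the set $E(q,Cq^{2+\ep})$ is empty for large~$C$. This proves~(i). Part~(ii) follows from $2+\eta-(1+\ep)(1-\eta)\le1-\ep/2$. For part~(iii), we need many candidates for the third summand.

\begin{lemma}\label{l:supply}
There is a positive multiple $n\ll q^{1+3\eta}$ of $q$, such that $a/n\in\FQ(M)$ for $\gg q^{1-6\eta}$ residues $a$ modulo~$n$.
\end{lemma}

\begin{proof}
The projective line over $\Z/q\Z$ has $\psi:=q\prod_{p\mid q}(1+1/p)$ points, where $q\le\psi\ll q^{1+\eta}$. Take $T^2=C_1q^{1+3\eta}$. Since $(1+3\eta)(1-\eta)\ge1+\eta$, we have $|\cA(0,T)|\ge2\psi$ for a large constant~$C_1$. Send each $\alpha\in\cA(0,T)$ to the point of the projective line given by the bottom row of $\gamma(\alpha,T)$. At least $\psi\ge q$ elements $\alpha$ have the same image as some $\alpha'\neq\alpha$.

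Apply Lemma~\ref{l:glue} to such a pair, with $T'=T$. Then $q$ divides~$D$, and $D\ne0$ by \eqref{eq:A}. We obtain $z_\alpha=U/D\in\FQ(M)$ with
\[
q\le|D|\ll q^{1+3\eta}\qquad\text{and}\qquad|z_\alpha-\alpha|\le2L/q.
\]
By the separation in \eqref{eq:A}, each value of $z_\alpha$ modulo $1$ comes from $\ll1+T^2/q\ll q^{3\eta}$ elements~$\alpha$. So there are $\gg q^{1-3\eta}$ such values. Their denominators take $\ll q^{3\eta}$ values, and we let $n$ be the most frequent one.
\end{proof}

Now fix $b/q$, and let $n$ be as in the lemma. The differences $b/q-a/n=b'/n$ with $a/n\in\FQ(M)$ give $\gg q^{1-6\eta}$ residues $b'$ modulo~$n$. Let $K\ge1$ and $H:=Kq^{1+50\eta}$. By Lemma~\ref{l:exc},
\[
|E(n,H)|\,\ll\, K^{-1/2}\,q^{(1+3\eta)(2+\eta)-(1+50\eta)(1-\eta)}\,\le\, K^{-1/2}\,q^{1-6\eta}.
\]
Since $n$ has $\ll q^\eta$ divisors, the number of residues with $\gcd(b',n)>Kq^{10\eta}$ is
\[
\ll\, q^\eta\,n/(Kq^{10\eta})\,\ll\, K^{-1}q^{1-6\eta}.
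\]
For a large constant $K$, one of our residues $b'$ avoids both sets. Then $b/q=a/n+x+y$, where $x,y\in\FQ(M)$ have a common denominator $D\le H$. This $D$ is a multiple of $n/\gcd(b',n)$. Hence $D\gcd(b',n)\le K^2q^{1+60\eta}$ is a common denominator of all three summands. This proves~(iii).\qed

\subsection{Proof of Theorem~\ref{t:mobius}}
All constants in this proof depend only on $k$ and~$m$. We may assume that $\ep\le1/((m+2)H^2)$. Then $x=\infty$ cannot satisfy $|g_1(x)-g_1(\alpha)|<\ep$, so it suffices to find $x\in\Q\cup\{\infty\}$. Replace $\alpha$ by $g_1(\alpha)$ and each $g_i$ by $g_ig_1^{-1}$. Then replace $g_i$ by $1-g_i$ whenever the determinant is negative. This changes $m$ and $M$ by at most one, and $H$ to at most $4H^2$. So we may assume that $g_1$ is the identity and that all $g_i$ act on~$\HH$.

Put $N:=3\prod_i\det g_i\le H^{O(1)}$. Then $g_i\Gamma(N)g_i^{-1}\subseteq\SL_2(\Z)$ for all~$i$, so the function
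\[
h(z):=\max_i\,\hgt(g_iz)
\]
is $\Gamma(N)$-invariant. Also, $\log h$ is $1$-Lipschitz. We choose two points where $h$ is bounded, and then connect them on the surface~$X_N$.

Let $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be one of the $g_i$. Since $|a\alpha+b|\le|c\alpha+d|$, we have
\[
1\le\det g=a(c\alpha+d)-c(a\alpha+b)\le2H\,|c\alpha+d|.
\]
Consequently, for complex $z$ with $|z-\alpha|\le1/(4H^2)$,
\begin{equation}\label{eq:distort}
g(z)-g(\alpha)=\frac{g'(\alpha)\,(z-\alpha)}{1+\zeta},\qquad\text{where}\quad0<g'(\alpha)\le8H^4,\quad|\zeta|\le\tfrac12.
\end{equation}
Here $\zeta=c(z-\alpha)/(c\alpha+d)$. Put $z_0:=\alpha+\ii\kappa\ep H^{-4}$, where the constant $0<\kappa\le1/16$ is chosen at the end. By \eqref{eq:distort}, the point $g_iz_0$ has imaginary part at most~$1$ and lies within distance $1$ of $\ell_{g_i(\alpha)}$.

Next, choose $\tau_i\in\SL_2(\Z)$ such that $f_i:=\tau_ig_i$ is upper triangular. Then $f_i$ is an affine map with slope in $(0,2H^2]$. Lemma~\ref{l:cantor}, with $R=2k+1$ and $j_0$ sufficiently negative, gives $\xi\in\R$ with $f_i(\xi)\in F(8R^2)$ for all~$i$. Put $z_1:=\xi+\ii/(2H^2)$. The point $f_iz_1$ has imaginary part at most~$1$ and lies on $\ell_{f_i(\xi)}$.

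Let $B_0$ and $B_1$ be the open balls of radius $1$ around $z_0$ and~$z_1$. By \eqref{eq:dict}, we have $h\le Y_0$ on both balls, for a constant $Y_0$ that does not depend on~$\kappa$.

Let $\theta:=\pi/20$, and let $t_0,\Delta$ be given by Lemma~\ref{l:broken}. Fix a constant $t\ge t_0$ so large that:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $Y:=e^{2t}>Y_0$;
\item the norm in Lemma~\ref{l:selberg} is at most $1/20$;
\item on a circle of radius $t$ in $\HH$, the points with larger imaginary part than the center form a proportion at most $1/(20k)$.
\end{enumerate}
An \emph{admissible path from $B_0$} descends vertically from $\infty$ to a point of $B_0$, and then follows finitely many geodesic segments of length~$t$. We require that $h<Y$ at all its vertices, including the last one, and that all its angles exceed~$\theta$. Define admissible paths from $B_1$ in the same way.

\begin{lemma}\label{l:expand}
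For some $j\ll\log H$, the endpoints of the admissible paths from $B_0$ with $j$ segments project to a subset of $X_N$ of measure greater than $4/5$. The same holds for~$B_1$.
\end{lemma}

\begin{proof}
Suppose that $h(z)<Y$, and let $w$ run over the circle of radius $t$ around~$z$. If $\hgt(g_iz)<e^t$, then $\hgt(g_iw)<Y$ for all~$w$. Otherwise, choose $p$ with $\hgt_p(g_iz)=\hgt(g_iz)\ge e^t$. Then $\hgt_p(g_iw)\ge1$, which forces $\hgt(g_iw)=\hgt_p(g_iw)$. By~(c), this exceeds $\hgt_p(g_iz)$ for a proportion at most $1/(20k)$ of the points~$w$. Summing over~$i$, we have $h(w)\ge Y$ for a proportion at most $1/20$. The angle condition excludes a further $1/20$. Thus every admissible path can be extended in at least $9/10$ of the directions.

Let $\cR_j\subseteq X_N$ be the set of endpoints after $j$ segments, and put $\mu_j:=\mu(\cR_j)$. The set $\cR_j$ is open, since admissibility is preserved when all vertices are moved by an isometry close to the identity. We have shown that $\mathcal M_t\mathbf 1_{\cR_{j+1}}\ge9/10$ on~$\cR_j$. By~(b),
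\[
\tfrac9{10}\,\mu_j\,\le\,\langle\mathbf 1_{\cR_j},\mathcal M_t\mathbf 1_{\cR_{j+1}}\rangle\,\le\,\mu_j\mu_{j+1}+\tfrac1{20}\sqrt{\mu_j\mu_{j+1}}\,.
\]
Therefore $\mu_{j+1}>4/5$ or $\mu_{j+1}\ge4\mu_j$.

Since $g_1$ is the identity, the centers of $B_0$ and $B_1$ project into a fixed compact subset of $\SL_2(\Z)\backslash\HH$. So the image of each ball in $X_N$ has area $\gg1$, and $\mu_0\gg N^{-3}$. The lemma follows.
\end{proof}

Let $\cU_0$ be the set of unit tangent vectors of $X_N$ that are based at the endpoint of one of these paths from $B_0$, and make an angle greater than $\theta$ with its last piece. Define $\cU_1$ similarly. Both sets are open, with normalized Liouville measure at least $\frac45\cdot\frac{19}{20}>\frac12$. Flowing for time $t$ and then reversing the direction preserves this measure, so it takes some vector of $\cU_0$ into~$\cU_1$.

Join the two corresponding paths by this segment, and lift to~$\HH$. We obtain $\omega\in\Gamma(N)$ and a path $\Pi$ from $\infty$ to $x:=\omega(\infty)$, with all angles greater than~$\theta$. It consists of
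\begin{itemize}
\item the vertical ray down to a point $z_0'\in B_0$,
\item $O(\log H)$ segments of length~$t$, on which $h\le e^tY$,
\item the image under $\omega$ of the vertical ray above a point $z_1'\in B_1$.
\end{itemize}
We check that $x$ has the three required properties.

\smallskip\noindent\emph{Approximation.}
By Lemma~\ref{l:broken}, we have $x\ne\infty$, and $\ell_x$ passes within distance $\Delta+1$ of~$z_0$. Thus $|x-\alpha|\le\kappa\ep H^{-4}\sinh(\Delta+1)$. For a small enough constant~$\kappa$, equation \eqref{eq:distort} gives $|g_i(x)-g_i(\alpha)|<\ep$.

\smallskip\noindent\emph{Denominators.}
Let $D$ be the denominator of~$x$. We have
\[
\hgt_x(\alpha+\ii)\le D^{-2}\qquad\text{and}\qquad\hgt_x(\omega z_1)=\hgt_\infty(z_1)=1/(2H^2).
\]
The points $\alpha+\ii$ and $\omega z_1$ are at distance $O(\log(H/\ep))$, so $D\le(H/\ep)^{O(1)}$. Since $|x|\le2$, the denominator of $g_i(x)$ is at most $3HD$.

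\smallskip\noindent\emph{Partial quotients.}
Fix $i$ and a rational $p\ne g_i(x)$. Let $\Pi'$ be the part of $\Pi$ after~$z_0'$, and let $\Lambda$ be the vertical ray above $g_iz_0'$. Consider the triangle with vertices $\infty$, $g_iz_0'$ and $g_i(x)$. As in every hyperbolic triangle, each side is within distance $1$ of the union of the other two. By Lemma~\ref{l:broken} for~$\Pi'$, the line $\ell_{g_i(x)}$ is then within distance $\Delta+1$ of $\Lambda\cup g_i\Pi'$. So by \eqref{eq:dict}, it suffices to show that $\hgt_p\ll1$ on this union.

The ray $\Lambda$ is within distance $2$ of $\ell_{g_i(\alpha)}$, where $\hgt_p\ll1$ by \eqref{eq:dict}. On the segments of $g_i\Pi'$ we have $\hgt_p\le e^tY$. For the last ray, write
\[
g_i\,\omega=\chi f_i,\qquad\text{where}\quad\chi:=(g_i\,\omega\, g_i^{-1})\,\tau_i^{-1}\in\SL_2(\Z).
\]
Then $\chi(\infty)=g_i(x)$, so $\chi^{-1}(p)\ne\infty$. The map $\chi^{-1}$ takes the last ray of $g_i\Pi'$ to the vertical ray above $f_iz_1'$. That ray is within distance $1$ of $\ell_{f_i(\xi)}$, where $\hgt_{\chi^{-1}(p)}\ll1$ by \eqref{eq:dict}. Hence $g_i(x)$ is $M$-badly approximable for a constant~$M$.\qed

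\subsection{Proof of Corollary~\ref{c:pos}}
First let $w\ge1$. Write $w=x+y$ by Theorem~\ref{t:denom}(i) with $\ep=1$, and move an integer between the summands so that $0\le x<1$. Then $y>0$, and \eqref{eq:S} gives the bound.

Now let $w<1$. Take $R=10$, and let $j_0\ge1$ be maximal with $R^{j_0-1}\le4/w^2$. Then
\[
R^{-j_0}\le\min\{w^2/4,\,1/10\}\le w/6,
\]
so $[w/3,2w/3]$ contains an interval of level~$j_0$. Apply Lemma~\ref{l:cantor} on this interval to the maps $z$ and $w-z$. Let $\alpha$ be a safe point, and put $\beta:=w-\alpha$.

Both $\alpha$ and $\beta$ are at distance at least $1/(800v^2)$ from every fraction $u/v$ with $v>1/w$, and in particular are irrational. A positive fraction with $v\le1/w$ is at least~$w$, so its distance from $\alpha$ and $\beta$ is at least $u/(3v)\ge1/(3v^2)$. By \eqref{eq:conv}, all partial quotients of $\alpha$ and $\beta$ after the first are at most $800$. Their first partial quotients $a$ and $a'$ are at most $3/w$.

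Apply Theorem~\ref{t:mobius} to
\[
g_1(z)=\frac1z-a\qquad\text{and}\qquad g_2(z)=\frac1{w-z}-a',
\]
with $m=800$, $\ep=1/802$ and $H=O(q^2)$. We obtain a rational $x$ such that $g_1(x),g_2(x)\in\FQ(M)\cap(0,1)$ have denominators $(2q)^{O(1)}$. Then $x=1/(a+g_1(x))$ and $y:=w-x=1/(a'+g_2(x))$ are positive. By \eqref{eq:S}, we have $\rS(x)+\rS(y)\le6/w+O(\log2q)$.\qed

\subsection{Proof of Theorem~\ref{t:poset}}
We recall two known constructions. The first is from \cite{KS,CP}. For every rational $s\ge1$, it gives a poset $P$ of width at most two and a minimal element $z$, with $\rho(P,z)=s$ and $|P|=\rS(s)$.

For $s=1$, take a single point. Given $(P,z)$, form $P'$ by adding an element $z'$ below all elements except~$z$. Then $e(P')=e(P)+e(P-z)$, and so
\[
\rho(P',z)=1+\rho(P,z)\qquad\text{and}\qquad\rho(P',z')=1+1/\rho(P,z).
\]
The claim follows by induction on $\rS(s)$. The poset remains a union of two chains, since $z'$ can be added to the chain that does not contain~$z$.

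The second construction is Ghodsi's overlap \cite[Lemma~3.1]{Gho}, a variant of the flip-flop construction in \cite{CP}. Let $z_1\in P_1$ and $z_2\in P_2$ be minimal. Take the dual of $P_1$ together with $P_2$, identify $z_1$ and $z_2$ to one element~$z$, and place all of $P_1-z_1$ below all of $P_2-z_2$. Call the result~$P$.

A linear extension of $P-z$ is a pair of linear extensions of the two halves. The positions available to $z$ in the two halves have exactly one position in common. Since $\rho$ is the average number of available positions, we get
\[
\rho(P,z)=\rho(P_1,z_1)+\rho(P_2,z_2)-1\qquad\text{and}\qquad|P|=|P_1|+|P_2|-1.
\]
Every antichain of $P$ is an antichain of $P_1$ or of $P_2$, so the width does not increase.

Now write $(d-c)/c=x+y$ by Corollary~\ref{c:pos}, and overlap the posets for $1+x$ and $1+y$. The result has $\rho(P,z)=d/c$ and $|P|=1+\rS(x)+\rS(y)$, which gives the stated bound.\qed

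\subsection{Proof of Proposition~\ref{p:three}}
The sets $F(3)$ and $K:=F(3)\cup\FQ(3)$ are $\Z$-periodic, compact modulo~$1$, and have Lebesgue measure zero. By \eqref{eq:real}, the complement of the closed set $F(3)+F(3)$ has positive measure. The set $K+K$ is the union of $F(3)+F(3)$ and countably many translates of~$K$, so $K+K\neq\R$. Since $K+K$ is closed, it misses a rational number.\qed

\subsection{Proof of Proposition~\ref{p:poset}}
Let $n:=|P|$. A linear extension of $P-z$ has at most $n$ positions for~$z$, so $d/c\le n$. If $P$ is a union of two chains, then $d\le e(P)\le2^n$.

For the remaining bound, note that $e(P)-e(P-z)$ counts the linear extensions of $P$ in which $z$ is immediately followed by an element incomparable to it. Since $d>c$, some element is incomparable to~$z$. In a given linear extension of $P$, let $y$ be the last such element before~$z$. If there is none, let $y$ be the first such element after~$z$.

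All elements between $y$ and $z$ are incomparable to~$y$, so we can move $y$ to the position immediately after~$z$. This map is at most $n$-to-one, since the old position of $y$ determines the preimage. Hence $e(P)\le n\big(e(P)-e(P-z)\big)$, that is, $n\ge d/(d-c)$.\qed

\section{Final remarks and open problems}

\subsection{}
By Theorem~\ref{t:main} and Proposition~\ref{p:three}, the least $m$ with $\FQ(m)+\FQ(m)=\Q$ is between $4$ and~$7$. We conjecture that it is Hall's constant~$4$. The only loss in our argument is the merged entry in Lemma~\ref{l:glue}. Avoiding it would require control over the partial quotients at which the two expansions meet.

\subsection{}
We do not answer Bourgain's first question, in which the denominator is exactly~$q$. For a prime~$q$, a positive answer implies Zaremba's conjecture for that denominator. Proofs of Zaremba's conjecture were recently given in preprints by Shkredov \cite{Shk26} for primes and by Zhang \cite{Zha} in general. We do not use these results. A weaker open problem is to replace $2+\ep$ by $1+\ep$ in Theorem~\ref{t:denom}(i). We also do not know how to find the two summands in time polynomial in $\log q$.

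\subsection{}
Several of our ingredients have classical predecessors. The finiteness of the set of states goes back to Hall \cite{Hall} and Raney \cite{Ran}, who computed M\"obius images of continued fractions by finite procedures. The computation in Lemma~\ref{l:glue}(iii) is a relative of the folding lemma \cite{PS}, where a word is followed by its own reversal. The existence of a small multiple of $q$ as in Lemma~\ref{l:supply} is the modular form of Zaremba's conjecture. For prime $q$, it was studied in \cite{MS,Shk22} by means of growth in groups, and the exponent $1+\ep$ appears in the second paper.

\end{document}
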